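\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dto}{\overset{d}{\longrightarrow}}
\newcommand{\pto}{\overset{p}{\longrightarrow}}

\begin{document}

\title{Using Invertibility in a Shock to Derive the\\ Distribution of Matching on Estimated Scores}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This paper derives the large-sample distribution of matching on an estimated propensity score, or on an estimated expected outcome, for the estimators that are computed in practice. The available theory for matching with replacement requires the estimated coefficients to be rounded to a grid. For matching without replacement there appears to be no such theory when the treated and control groups are of comparable size. One argument closes both gaps. Given most of the sample, a monotone equation ties the estimated coefficients to a shock contributed by the remaining observations, and inverting it yields their conditional density. Nearest-neighbor matching has the Abadie--Imbens limit without rounding. Greedy and optimal pair matching are root-$n$ normal, with a common variance, whenever the propensity score does not exceed one half. This threshold is sharp.

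\medskip
\noindent Keywords: propensity score, matching without replacement, two-step estimation, discretization, monotonicity
\end{abstract}

\section{Introduction}

This paper supplies the distribution theory for a standard procedure in program evaluation. A researcher fits a score, usually a logit propensity score (Rosenbaum and Rubin, 1983). She matches treated units to controls with similar fitted scores in the same sample and averages the differences in outcomes. We cover nearest-neighbor matching with replacement, as well as greedy (Rubin, 1973) and optimal (Rosenbaum, 1989) matching without replacement.

Two problems have remained open. The first concerns the estimated score. Sampling error moves each fitted score by an amount of order $n^{-1/2}$, while neighboring scores are only about $n^{-1}$ apart. Estimation therefore reshuffles the matches, and the usual equicontinuity arguments for two-step estimators are unavailable. Abadie and Imbens (2016) found the variance formula for matching with replacement. Their theorems, which use Le Cam's discretization as in Andreou and Werker (2012), concern a modified estimator. The coefficients are rounded to a grid of mesh $\delta/\sqrt n$, and $\delta$ goes to zero after $n$ goes to infinity. Rounding reshuffles the matches again, so these theorems do not give the distribution of the unrounded estimator.

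The second problem concerns matching without replacement. S\"avje (2022) showed that pair matching is generally inconsistent when the propensity score exceeds one half with positive probability. The primitive conditions for asymptotic normality in Abadie and Imbens (2012) let the controls outnumber the treated by a diverging factor. Abadie and Spiess (2022) assume that matching discrepancies are negligible, and Guo and Rothenh\"ausler (2023) study inference after matching on covariates. None of these papers gives the distribution after matching on an estimated score.

Our approach has a parallel in Bang, Gao, Postlewaite and Sieg (2021). They study inputs that are strictly monotone in a common shock, a functional dependence that earlier work had regarded as an obstacle. They observe that, given the conditioning variables, fixing an input fixes the shock, and they use this to match units on the expected outcome. We similarly exploit the dependence between the estimated coefficients $\hat\theta$ and the sample being matched. The first $n-m$ observations serve as the conditioning variables. The estimating function summed over the last $m$ observations serves as the shock, and $\hat\theta$ takes the place of the observed input. Fixing $\hat\theta$ fixes the shock, so $\hat\theta$ inherits its smoothness. Repeating this for $m$ between $n^{1/4}$ and a small fraction of $n$ shows that $\hat\theta$ cannot single out an atypical set of matches.

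The outcome is a general theorem on statistics that are erratic in a parameter but stable under the removal of observations. It has three consequences for matching. First, the formulas of Abadie and Imbens (2016) hold for the unrounded estimator. Second, matching $M$ controls to each treated unit without replacement is root-$n$ normal if the propensity score is at most $1/(M+1)$. For pairs, this is the entire region that S\"avje's result leaves open. Greedy and optimal matching have the same limit, and its variance is smaller than that of matching with replacement. Third, the theory also covers matching on an estimated expected outcome, known as predictive mean matching (Little, 1988) or prognostic score matching (Hansen, 2008).

Later work on estimated scores builds on the argument of Abadie and Imbens (Yang and Kim, 2020; He and Han, 2024) or splits the sample (Kormos, van der Pas and van der Vaart, 2023). To our knowledge, the results here are the first for a fixed number of matches that require neither rounding nor splitting. They also allow the density of the score to vanish. In return, we assume more moments of the outcome than Abadie and Imbens do.

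Several of our tools are known. The density of an estimator is expressed through that of its estimating function by Skovgaard (1990). Separating an absolutely continuous component in a local limit theorem goes back to Prokhorov (1952); see also Bally and Caramellino (2016). The representation of matching by weights, and the limiting second moment of nearest-neighbor weights, are due to Abadie and Imbens (2006, 2016). The exchange arguments in Lemma \ref{lem:weights} are standard in the theory of assignments.

Section \ref{sec:general} proves the general theorem, Section \ref{sec:matching} applies it to matching, and Section \ref{sec:conclusion} concludes. The remaining proofs are in the appendix.

\section{Statistics Evaluated at an Estimated Parameter}\label{sec:general}

\subsection{Model Setup}

Let $Z_1,Z_2,\dots$ be independent with common law $P$. A parameter $\theta_0\in\R^k$ is estimated from an $\R^k$-valued estimating function
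\[
S_N(\theta):=\sum_{i\le N}s(Z_i,\theta).
\]
Let $U_N(\theta)$ be a real statistic, jointly measurable in $(Z_1,\dots,Z_N,\theta)$. We want the distribution of $U_n(\hat\theta)$, and we assume no continuity of $U_n$ in $\theta$. Throughout, $\|\cdot\|_q$ is the $L^q$ norm, $\varphi_V$ is the $\mathcal N(0,V)$ density, and $C$ and $c_0$ are positive constants that may change between lines.

\begin{assumption}[Regular First Step]\label{a:first}
$\hat\theta\pto\theta_0$ and $\P\{S_n(\hat\theta)=0\}\to1$. On a ball $\Theta$ around $\theta_0$, the derivative $\nabla_\theta s$ exists, is bounded, and is continuous in $\theta$. At $\theta_0$, $\E s=0$, $\Omega:=\E[ss']$ is finite, and $J:=-\E\nabla_\theta s$ is nonsingular.
\end{assumption}

\begin{example*}[Propensity Score Matching]
Let $D$ be a binary treatment, $X$ a bounded vector of covariates, and $Y$ an outcome. For a logit model, $s(Z,\theta)=X\{D-F(X'\theta)\}$ with $F$ logistic. The log likelihood is strictly concave, so $-S_n$ is a strictly monotone map. Assumption \ref{a:first} holds when the model is correct and $\E[XX']$ is nonsingular. The statistic $U_N(\theta)$ is the centered sum of matched differences when the first $N$ units are matched on $F(X'\theta)$.
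\end{example*}

The second condition asks that a few observations can move the estimating function continuously in every direction.

\begin{assumption}[Continuous Shock]\label{a:shock}
There are an integer $\ell$, a number $\kappa\in(0,1)$ and a probability law $Q$ with $P^{\otimes\ell}\ge\kappa Q$ such that, under $Q$, $S_\ell(\theta)$ has a Lebesgue density bounded by $C$ for every $\theta\in\Theta$.
\end{assumption}

Subsection \ref{sub:shock} shows that one continuous covariate is enough. The third condition replaces continuity in the parameter by stability in the data.

\begin{assumption}[Stability]\label{a:stable}
\leavevmode
\begin{itemize}
\item[(i)] There is $a>0$ such that, for all finite $H$ and $q$, some $C$ satisfies
\[
\|U_{n-m'}(\theta)-U_{n-m}(\theta)\|_q\le C\sqrt n\,(m/n)^a
\]
for all large $n$, all $0\le m'<m\le n/2$ and all $|\theta-\theta_0|\le H/\sqrt n$.
\item[(ii)] $U_n(\hat\theta)-U_{n-m}(\hat\theta)=o_p(\sqrt n)$ for every nonrandom sequence $m\le n^{1/4}$.
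\end{itemize}
\end{assumption}

\begin{assumption}[Limit at Nonrandom Parameters]\label{a:limit}
There are $b\in\R^k$ and a random vector $(A,B)$ such that, whenever $h_n\to h$ in $\R^k$,
\[
n^{-1/2}\big(U_n(\theta_0+h_n/\sqrt n),\,S_n(\theta_0)\big)\dto(A+b'h,\,B).
\]
\end{assumption}

\begin{example*}[Propensity Score Matching Continued]
Removing $m$ units changes the set of controls used in pair matching by at most $2m$ elements, whatever the value of $\theta$. This gives Assumption \ref{a:stable}(ii), the only condition on $U$ that involves $\hat\theta$. The other conditions concern nonrandom $\theta$, where the scores of different units are independent.
\end{example*}

\subsection{Main Result}

\begin{thm}\label{thm:plug}
Under Assumptions \ref{a:first}--\ref{a:limit},
\[
n^{-1/2}U_n(\hat\theta)\dto A+b'J^{-1}B.
\]
\end{thm}

The inversion is the central step of the paper, so we give the proof here. It uses one local limit lemma from the appendix.

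\begin{proof}
Write $\theta_h:=\theta_0+h/\sqrt n$ and $\hat h:=\sqrt n(\hat\theta-\theta_0)$, and fix $H<\infty$. By Assumption \ref{a:first}, the law of large numbers and dominated convergence, $\nabla S_n/n\pto-J$ uniformly on shrinking neighborhoods of $\theta_0$. Hence $\hat h$ is tight. Moreover, for some $\delta_n\to0$ the event
\[
\mathcal G_n:=\Big\{S_n(\hat\theta)=0,\ |\hat h|<H,\ \sup_{|h|\le H}\|J^{-1}\nabla S_n(\theta_h)\|_{\rm op}\le(1+\delta_n)n\Big\}
\]
satisfies $\P(\mathcal G_n^c)\le\P\{|\hat h|\ge H\}+o(1)$.

Cut the sample into blocks of $\ell$ observations, counting backward from observation $n$. By Assumption \ref{a:shock} we may generate the blocks independently as follows. With probability $\kappa$ a block is \emph{marked} and drawn from $Q$. Otherwise it is drawn from $(P^{\otimes\ell}-\kappa Q)/(1-\kappa)$. For a multiple $m$ of $\ell$, let $\mathcal E_m$ be the event that the last $m$ observations contain at least two marked blocks. These events increase with $m$, and $\P(\mathcal E_m)\to1$ as $m\to\infty$. Define the shock
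\[
\tilde S_m(\theta):=S_n(\theta)-S_{n-m}(\theta).
\]
By Lemma \ref{lem:llt}, the measure $\P\{\tilde S_m(\theta)\in\cdot\,,\ \mathcal E_m\}$ has a continuous density $p_{m,\theta}\le Cm^{-k/2}$.

\medskip
\textbf{Step 1} (Inversion). Fix the values of $Z_1,\dots,Z_{n-m}$ and a point $|h|\le H$. On $\mathcal G_n$, the inequality $|\hat h-h|\le r$ implies
\[
\big|J^{-1}\{\tilde S_m(\theta_h)+S_{n-m}(\theta_h)\}\big|=\big|J^{-1}\{S_n(\theta_h)-S_n(\hat\theta)\}\big|\le(1+\delta_n)\sqrt n\,r.
\]
Confining the estimator to a ball thus confines the shock to an ellipsoid centered at $-S_{n-m}(\theta_h)$. The volume of the ellipsoid is $(1+\delta_n)^kn^{k/2}|\det J|$ times that of the ball. The shock and $\mathcal E_m$ are independent of the fixed observations, and $p_{m,\theta}$ is bounded. It follows that the measure $\P\{\hat h\in\cdot\,,\ \mathcal G_n\cap\mathcal E_m\mid Z_1,\dots,Z_{n-m}\}$ has a density $f_m$, which vanishes for $|h|\ge H$. Letting $r\to0$, Lebesgue's differentiation theorem gives, for almost every $|h|<H$,
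\begin{equation}\label{eq:inv}
f_m(h)\le(1+\delta_n)^kn^{k/2}|\det J|\;p_{m,\theta_h}\big(-S_{n-m}(\theta_h)\big)\le C(n/m)^{k/2}.
\end{equation}

\medskip
\textbf{Step 2} (Removing a Fraction of the Sample). Fix $\alpha\in(0,1/2)$. Put $m_0:=\ell\lfloor\alpha n/\ell\rfloor$ and $m_{j+1}:=\ell\lfloor m_j/(2\ell)\rfloor$, stopping at the first $j^*$ with $m_{j^*}\le n^{1/4}$. For large $n$ we have $m_j/3\le m_{j+1}\le m_j/2$. The increment
\[
I_j(h):=n^{-1/2}\{U_{n-m_{j+1}}(\theta_h)-U_{n-m_j}(\theta_h)\}
\]
depends only on the first $n-m_{j+1}$ observations. Let $\mathcal G:=\mathcal G_n\cap\mathcal E_{m_{j^*}}$ and take $q\ge\max(1,k/a)$. Using \eqref{eq:inv} with $m=m_{j+1}$, and then Assumption \ref{a:stable}(i),
\[
\E\big[|I_j(\hat h)|^q\mathbf 1_{\mathcal G}\big]\le C\Big(\frac n{m_{j+1}}\Big)^{k/2}\int_{|h|\le H}\E|I_j(h)|^q\,dh\le C\Big(\frac{m_j}n\Big)^{aq/2}.
\]
Hence $\sum_{j<j^*}\|I_j(\hat h)\mathbf 1_{\mathcal G}\|_q\le C\alpha^{a/2}$, where $C$ depends on $H$ but not on $\alpha$. Assumption \ref{a:stable}(ii) handles the last $m_{j^*}$ observations. Let $N:=n-m_0$, and let $\phi$ be $1$-Lipschitz with $|\phi|\le1$. We obtain
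\begin{equation}\label{eq:remove}
\Big|\E\phi\Big(\frac{U_n(\hat\theta)}{\sqrt n}\Big)-\E\phi\Big(\frac{U_N(\hat\theta)}{\sqrt n}\Big)\Big|\le C\alpha^{a/2}+2\P\{|\hat h|\ge H\}+o(1).
\end{equation}

\medskip
\textbf{Step 3} (Averaging over the Shock). Take $m=m_0$ and write $\bar S:=S_N(\theta_0)/\sqrt n$. For fixed $h$, Assumption \ref{a:first} gives
\[
n^{-1/2}\{-S_N(\theta_h)-m\,\E s(Z,\theta_h)\}=Jh-\bar S+o_p(1).
\]
By Lemma \ref{lem:llt}, the middle expression in \eqref{eq:inv} therefore equals $f^*(h)+o_p(1)$, where
\[
f^*(h):=|\det J|\,\varphi_{\alpha\Omega}(Jh-\bar S)
\]
is a probability density in $h$. Bounded convergence yields $\E\int(f_m-f^*)_+\to0$. Since $\E\int f_m=\P(\mathcal G_n\cap\mathcal E_m)$, we get $\E\int|f_m-f^*|\le\P\{|\hat h|\ge H\}+o(1)$. Consequently,
\begin{equation}\label{eq:average}
\Big|\E\phi\Big(\frac{U_N(\hat\theta)}{\sqrt n}\Big)-\int\E\Big[\phi\Big(\frac{U_N(\theta_h)}{\sqrt n}\Big)f^*(h)\Big]dh\Big|\le2\P\{|\hat h|\ge H\}+o(1).
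\end{equation}

The integrand involves only nonrandom parameter values. Put $\lambda:=1-\alpha$. By Assumption \ref{a:limit}, applied at sample size $N$, it converges for each $h$ to
\[
\E\big[\phi(\sqrt\lambda A+\lambda b'h)\,|\det J|\,\varphi_{\alpha\Omega}(Jh-\sqrt\lambda B)\big].
\]
It is dominated by $\E f^*(h)$, and these probability densities converge in $L^1$ by Scheff\'e's lemma. The integral in \eqref{eq:average} thus converges to
\[
\E\phi\Big(\sqrt\lambda A+\lambda b'J^{-1}\big(\sqrt\lambda B+\sqrt\alpha B^*\big)\Big),
\]
where $B^*\sim\mathcal N(0,\Omega)$ is independent of $(A,B)$. Combine this with \eqref{eq:remove} and \eqref{eq:average}. Letting $n\to\infty$, then $\alpha\to0$, then $H\to\infty$ proves the theorem.
\end{proof}

\begin{rem}
The sample is divided only in the proof. Both $\hat\theta$ and $U_n$ use all $n$ observations.
\end{rem}

\subsection{Discussion of Assumption \ref{a:shock}}\label{sub:shock}

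Applied specifications contain an intercept and many discrete covariates. The next result allows for both.

\begin{prop}\label{prop:shock}
Let $X$ be bounded, $\E[XX']$ nonsingular, and $0<\P\{D=1\mid X\}<1$. Assumption \ref{a:shock} holds, for $\Theta$ small enough, in each of the following cases.
\begin{itemize}
\item[(i)] $s$ is the logit or probit likelihood score, the first coordinate $\theta_{0,1}$ of $\theta_0$ is nonzero, and the first covariate has a conditional density given the others.
\item[(ii)] $s=(1-D)X(Y-X'\theta)$, and $Y$ has a conditional density given $X$ and $D=0$.
\end{itemize}
\end{prop}

\begin{proof}
(i) When $D=d$ we have $s=x\,g_d(x'\theta)$, with $g_1:=F'/F>0$ and $g_0:=-F'/(1-F)<0$. In both models $g_0',g_1'<0$, so $g_1g_0'-g_0g_1'<0$. The derivative of $s$ in the first covariate $x_1$, at $\theta_0$, is $e_1g_d+\theta_{0,1}x\,g_d'$, where $e_1$ is the first unit vector. A vector $v$ orthogonal to this derivative for both values of $d$ must therefore satisfy $v'x=0$. Since $\E[XX']$ is nonsingular, there are $k$ support points $(x^j,d^j)$ at which the derivatives are linearly independent.

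Take $\ell=k$. Let $Q$ be $P^{\otimes k}$ conditioned on the following event: for each $j$, $D_j=d^j$, $X_j$ lies in a small box around $x^j$, and the conditional density of the first covariate is at most $C$ at $X_j$. The event has positive probability for large $C$. Hold the other covariates fixed and consider the map from the $k$ first covariates to $S_k(\theta)$. If the boxes and $\Theta$ are small, its Jacobian is uniformly close to one nonsingular matrix. The map is then injective, with determinant bounded away from zero. A change of variables bounds the density of $S_k(\theta)$ under $Q$.

(ii) Use $k$ controls near linearly independent support points of $X$, at which the conditional density of $Y$ is at most $C$. Then $S_k(\theta)$ is affine in $(Y_1,\dots,Y_k)$, with determinant bounded away from zero.
\end{proof}

\section{Estimation of Treatment Effects by Matching}\label{sec:matching}

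\subsection{Estimation Procedure}

We observe $(X_i,D_i,Y_i)$ with $Y_i=Y_i(D_i)$, and the target is
\[
\tau:=\E[Y(1)-Y(0)\mid D=1].
\]
Each unit also receives an independent uniform number $\xi_i$, and $Z_i:=(X_i,D_i,Y_i,\xi_i)$. Fix the number of matches $M$ and a continuously differentiable function $\Lambda$ with $\Lambda'>0$. The score at $\theta$ is $T_\theta:=\Lambda(X'\theta)$. This allows matching on either the fitted probability or its logit.

\medskip
\textbf{Step 1} (Score): compute $\hat\theta$ and $T_i=\Lambda(X_i'\hat\theta)$.

\textbf{Step 2} (Matching): give each treated unit $M$ controls, using the distance $|T_i-T_j|$ and one of three rules.
\begin{itemize}
\item \emph{Nearest neighbors, with replacement.} Each treated unit takes its $M$ nearest controls.
\item \emph{Greedy, without replacement.} The treated units are ordered by a fixed function of their own $(T_i,\xi_i)$, for instance at random or by score. Each in turn takes the $M$ nearest controls not yet taken.
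\item \emph{Optimal, without replacement.} The assignment minimizes the total distance.
\end{itemize}
Ties favor the smaller $\xi_i$. Under the optimal rule they favor the smaller sum of $\xi_i$ over the controls used.

\textbf{Step 3} (Averaging): let $K_i$ be the number of times unit $i$ is used as a control, divided by $M$, and set
\[
\hat\tau:=\frac{\sum_i(D_i-K_i)Y_i}{\sum_iD_i}.
\]

We set all $K_i=0$ if there are too few controls to carry out Step 2. Write $K_i^N(\theta)$ for the weights when the first $N$ units are matched on $T_\theta$, with $K_i^N=0$ for $i>N$. Then $\hat\tau-\tau=U_n(\hat\theta)/\sum_iD_i$, where
\begin{equation}\label{eq:U}
U_N(\theta):=\sum_{i\le N}\big\{D_i(Y_i-\tau)-K_i^N(\theta)Y_i\big\}.
\end{equation}

\subsection{Asymptotic Theory}

Let $\pi(X):=\E[D\mid X]$, $\bar\pi:=\E D$ and $\mu_d(X):=\E[Y(d)\mid X]$. Define the following functions of $T_\theta$:
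\begin{align*}
\gamma_\theta&:=\E[D\mid T_\theta], & \rho_\theta&:=\gamma_\theta/(1-\gamma_\theta),\\
\nu_\theta&:=\E[Y\mid T_\theta,D=0], & \sigma_\theta^2&:=\Var(Y\mid T_\theta,D=0).
\end{align*}
We drop the subscript at $\theta_0$ and write $s$ for $s(Z,\theta_0)$.

\begin{assumption}[Unconfoundedness and Overlap]\label{a:unconf}
$(Y(0),Y(1))$ is independent of $D$ given $X$, and $\eta\le\pi(X)\le1-\eta$ for some $\eta>0$. The vector $X$ is bounded, and so is $\E[|Y(d)|^q\mid X]$ for each $d$ and $q$.
\end{assumption}

\begin{assumption}[Score]\label{a:score}
\leavevmode
\begin{itemize}
\item[(i)] For a twice continuously differentiable $F$ with $F'>0$, either
\[
\text{(P)}\quad\pi(X)=F(X'\theta_0)\qquad\text{or}\qquad\text{(E)}\quad\mu_0(X)=F(X'\theta_0).
\]
\item[(ii)] $\theta_{0,1}\neq0$, and the first covariate has a bounded conditional density given the others.
\item[(iii)] For $\theta\in\Theta$, the function $\nu_\theta$ has a version with total variation at most $C$.
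\item[(iv)] $s$ does not depend on $\xi$, $|s|\le C(1+|Y|)$, and $\hat\theta$ is symmetric in the observations.
\end{itemize}
\end{assumption}

Case (P) is matching on the propensity score, and case (E) is matching on the expected outcome. Part (iii) holds if the functions $\nu_\theta$ are monotone or uniformly Lipschitz. The last condition is needed only without replacement.

\begin{assumption}[Enough Controls]\label{a:enough}
Let $\gamma^*:=1/(M+1)$. For $\theta\in\Theta$, $\gamma_\theta\le\gamma^*$ almost surely, and $\P\{\gamma_\theta>\gamma^*-x\}\le Cx$ for all $x>0$.
\end{assumption}

\begin{example*}[Propensity Score Matching Continued]
In case (P), Assumption \ref{a:enough} is equivalent to $\pi(X)\le\gamma^*$. Necessity follows by taking $\theta=\theta_0$. For sufficiency, note that $\gamma_\theta=\E[\pi(X)\mid T_\theta]\le\gamma^*$. If $\gamma_\theta>\gamma^*-x$, Markov's inequality gives $\P\{\pi(X)>\gamma^*-2x\mid T_\theta\}\ge1/2$. Hence
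\[
\P\{\gamma_\theta>\gamma^*-x\}\le2\P\{\pi(X)>\gamma^*-2x\}\le Cx,
\]
because $\pi(X)$ has a bounded density.
\end{example*}

Let $\zeta:=\mu_0$ in case (P) and $\zeta:=\pi$ in case (E). Define
\begin{align*}
\psi&:=D(Y-\nu-\tau)-(1-D)\rho\,(Y-\nu),\\
b&:=-\E\Big[\frac{F'(X'\theta_0)}{1-\gamma}\Cov\big(X,\zeta(X)\mid T\big)\Big],\\
v(\rho)&:=\begin{cases}\rho/M+\rho^2/(2M)&\text{with replacement},\\ \rho/M-\rho^2&\text{without replacement},\end{cases}
\end{align*}
and $V:=\E[(1-\gamma)v(\rho)\sigma^2]$.

\begin{thm}[Asymptotic Normality]\label{thm:match}
Suppose Assumptions \ref{a:first}, \ref{a:shock}, \ref{a:unconf} and \ref{a:score} hold. For the greedy and optimal rules, suppose also that Assumption \ref{a:enough} holds. Then
\[
\sqrt n(\hat\tau-\tau)\dto\mathcal N(0,\Sigma),\qquad\Sigma:=\bar\pi^{-2}\Big\{\E\big[(\psi+b'J^{-1}s)^2\big]+V\Big\}.
\]
\end{thm}

The proof is in Appendix \ref{sub:proof}. The matching rule enters the variance only through $V$, which measures the randomness of the weights around the odds $\rho$.

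\begin{cor}[Comparison of Matching Rules]
Under the assumptions of Theorem \ref{thm:match}, including Assumption \ref{a:enough}, greedy and optimal matching have the same limit distribution. Their asymptotic variance is lower than that of matching with replacement, with the same $M$, by
\[
\bar\pi^{-2}\Big(1+\frac1{2M}\Big)\E[(1-\gamma)\rho^2\sigma^2].
\]
\end{cor}

The first statement accords with the simulations of Gu and Rosenbaum (1993) and Austin (2014), in which the two rules achieve similar balance.

\begin{cor}[Maximum Likelihood Propensity Scores]\label{cor:mle}
In case (P), let $\hat\theta$ be the maximum likelihood estimator. Put
\[
\dot\tau:=\E\big[XF'(X'\theta_0)\{\mu_1(X)-\mu_0(X)-\tau\}\big],\qquad c:=\dot\tau-b.
\]
Then the variance in Theorem \ref{thm:match} satisfies
\[
\bar\pi^2\Sigma=\E\psi^2+V-c'J^{-1}c+\dot\tau'J^{-1}\dot\tau.
\]
Without replacement, $\E\psi^2+V=\E[D(Y-\nu-\tau)^2]+\E[D\sigma^2]/M$.
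\end{cor}

\begin{proof}
Here $s=XF'(D-F)/\{F(1-F)\}$, $J=\Omega$ and $\nu=\E[\mu_0\mid T]$. Thus
\[
\E[s\psi]=\E[XF'(\mu_1-\nu-\tau)]+\E[XF'\rho(\mu_0-\nu)]=\dot\tau-b,
\]
and the first claim follows by expanding the square. The second uses $\rho^2+v(\rho)=\rho/M$.
\end{proof}

With replacement, this is the formula of Abadie and Imbens (2016), now valid for the unrounded estimator. Their correction for the first step carries over unchanged to matching without replacement. If the conditional effect is constant, then $\dot\tau=0$ and estimating the score cannot increase the variance.

\begin{rem}[The Threshold Is Sharp]
The following argument is essentially that of S\"avje (2022). Suppose $\P\{\pi(X)>\gamma^*\}>0$, and let $Y(0)=Y(1)=\{(M+1)\pi(X)-1\}_+$, so that $\tau=0$. Every rule without replacement has $K_i\le(1-D_i)/M$. Therefore
\[
\frac1n\sum_i(D_i-K_i)Y_i\ge\frac1n\sum_i\Big(D_i-\frac{1-D_i}M\Big)Y_i\pto\frac{\E Y^2}M>0,
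\]
and $\hat\tau$ is inconsistent.
\end{rem}

\begin{rem}[Inference]
For independent, identically distributed data, subsampling intervals have correct asymptotic coverage if the normalized estimator has a continuous limit law and the subsample size diverges while remaining $o(n)$ (Politis and Romano, 1994). Theorem \ref{thm:match} therefore justifies subsampling Steps 1--3 whenever $\Sigma>0$.
\end{rem}

\subsection{Generalization to the Average Treatment Effect}

Let $\tau_e:=\E[Y(1)-Y(0)]$. Its matching estimator $\hat\tau_e$ imputes each unit's missing outcome by the average of its $M$ nearest neighbors in the other group, with replacement. Write $\nu_{(d)}$ and $\sigma_{(d)}^2$ for the mean and variance of $Y$ given $T$ and $D=d$, and set
\begin{align*}
\psi_e&:=\nu_{(1)}-\nu_{(0)}-\tau_e+\frac{D(Y-\nu_{(1)})}\gamma-\frac{(1-D)(Y-\nu_{(0)})}{1-\gamma},\\
V_e&:=\E\big[(1-\gamma)v(\rho)\sigma_{(0)}^2+\gamma\,v(1/\rho)\sigma_{(1)}^2\big],\\
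c_e&:=\E\Big[F'(X'\theta_0)\Big\{\frac{\Cov(X,\mu_1\mid T)}\gamma+\frac{\Cov(X,\mu_0\mid T)}{1-\gamma}\Big\}\Big].
\end{align*}

\begin{cor}\label{cor:ate}
In the setting of Corollary \ref{cor:mle} with replacement, suppose that Assumption \ref{a:score}(iii) also holds for $\E[Y\mid T_\theta,D=1]$. Then
\[
\sqrt n(\hat\tau_e-\tau_e)\dto\mathcal N\big(0,\ \E\psi_e^2+V_e-c_e'J^{-1}c_e\big).
\]
\end{cor}

This removes the rounding from the other main theorem of Abadie and Imbens (2016).

\section{Concluding Remarks}\label{sec:conclusion}

The dependence between an estimated score and the sample being matched has usually been avoided by rounding or by sample splitting. Inverting that dependence gives the limit distribution of the unmodified estimators. For matching without replacement on the propensity score, it does so up to the threshold at which consistency fails.

Our results assume bounded covariates, a parametric score and a fixed number of matches. They do not cover calipers that discard a positive fraction of the treated units, which change the estimand, and we have not studied finite-sample accuracy. Theorem \ref{thm:plug} makes no reference to matching, so it may also be useful for other statistics built from neighbors along an estimated index.

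\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item Abadie, A. and G. W. Imbens (2006): ``Large Sample Properties of Matching Estimators for Average Treatment Effects,'' \emph{Econometrica}, 74.
\item Abadie, A. and G. W. Imbens (2012): ``A Martingale Representation for Matching Estimators,'' \emph{Journal of the American Statistical Association}, 107.
\item Abadie, A. and G. W. Imbens (2016): ``Matching on the Estimated Propensity Score,'' \emph{Econometrica}, 84.
\item Abadie, A. and J. Spiess (2022): ``Robust Post-Matching Inference,'' \emph{Journal of the American Statistical Association}, 117.
\item Andreou, E. and B. J. M. Werker (2012): ``An Alternative Asymptotic Analysis of Residual-Based Statistics,'' \emph{Review of Economics and Statistics}, 94.
\item Austin, P. C. (2014): ``A Comparison of 12 Algorithms for Matching on the Propensity Score,'' \emph{Statistics in Medicine}, 33.
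\item Bally, V. and L. Caramellino (2016): ``Asymptotic Development for the CLT in Total Variation Distance,'' \emph{Bernoulli}, 22.
\item Bang, M., W. Gao, A. Postlewaite and H. Sieg (2021): ``Using Monotonicity Restrictions to Identify Models with Partially Latent Covariates,'' arXiv preprint.
\item Gu, X. S. and P. R. Rosenbaum (1993): ``Comparison of Multivariate Matching Methods: Structures, Distances, and Algorithms,'' \emph{Journal of Computational and Graphical Statistics}, 2.
\item Guo, K. and D. Rothenh\"ausler (2023): ``On the Statistical Role of Inexact Matching in Observational Studies,'' \emph{Biometrika}, 110.
\item Hansen, B. B. (2008): ``The Prognostic Analogue of the Propensity Score,'' \emph{Biometrika}, 95.
\item He, Y. and F. Han (2024): ``On Propensity Score Matching with a Diverging Number of Matches,'' \emph{Biometrika}, 111.
\item Kormos, M., S. van der Pas and A. van der Vaart (2023): ``Asymptotics of Caliper Matching Estimators for Average Treatment Effects,'' arXiv preprint.
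\item Little, R. J. A. (1988): ``Missing-Data Adjustments in Large Surveys,'' \emph{Journal of Business and Economic Statistics}, 6.
\item Politis, D. N. and J. P. Romano (1994): ``Large Sample Confidence Regions Based on Subsamples under Minimal Assumptions,'' \emph{Annals of Statistics}, 22.
\item Prokhorov, Yu. V. (1952): ``A Local Theorem for Densities,'' \emph{Doklady Akademii Nauk SSSR}, 83.
\item Rosenbaum, P. R. (1989): ``Optimal Matching for Observational Studies,'' \emph{Journal of the American Statistical Association}, 84.
\item Rosenbaum, P. R. and D. B. Rubin (1983): ``The Central Role of the Propensity Score in Observational Studies for Causal Effects,'' \emph{Biometrika}, 70.
\item Rubin, D. B. (1973): ``Matching to Remove Bias in Observational Studies,'' \emph{Biometrics}, 29.
\item S\"avje, F. (2022): ``On the Inconsistency of Matching without Replacement,'' \emph{Biometrika}, 109.
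\item Skovgaard, I. M. (1990): ``On the Density of Minimum Contrast Estimators,'' \emph{Annals of Statistics}, 18.
\item Yang, S. and J. K. Kim (2020): ``Asymptotic Theory and Inference of Predictive Mean Matching Imputation Using a Superpopulation Model Framework,'' \emph{Scandinavian Journal of Statistics}, 47.
\end{list}}

\appendix

\section{Proofs}

\subsection{Notation and Lemmas}

The first lemma uses the notation from the proof of Theorem \ref{thm:plug}.

\begin{lem}\label{lem:llt}
Under Assumptions \ref{a:first} and \ref{a:shock}, let $m=L\ell$ with $L\ge2$, and let $\theta\in\Theta$. The measure $\P\{\tilde S_m(\theta)\in\cdot\,,\ \mathcal E_m\}$ has a continuous density $p_{m,\theta}\le Cm^{-k/2}$. Moreover, $\Omega$ is nonsingular, and as $m\to\infty$ and $\theta\to\theta_0$,
\[
\sup_u\big|m^{k/2}p_{m,\theta}\big(m\,\E s(Z,\theta)+\sqrt m\,u\big)-\varphi_\Omega(u)\big|\to0.
\]
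\end{lem}

\begin{proof}
The law of $S_\ell(\theta_0)$ has an absolutely continuous component, so $\Omega$ is nonsingular. Let $\chi_1$ and $\chi_0$ be the characteristic functions of $S_\ell(\theta)$ for a marked and an unmarked block. Plancherel's identity gives $\int|\chi_1|^2\le C$.

Let $W$ be the difference of two independent marked block sums, so that $1-|\chi_1(\omega)|^2=\E[1-\cos\omega'W]$. The vector $W$ has a bounded density and bounded second moments. It therefore lies in a fixed ball with probability at least $1/2$. The part of that ball on which $1-\cos\omega'x\le c_0\min(|\omega|^2,1)$ is a union of slabs with volume $O(\sqrt{c_0})$, uniformly in $\omega\ne0$. For small $c_0$ it has probability at most $1/4$. After reducing $c_0$, we obtain
\[
R(\omega):=\kappa|\chi_1(\omega)|+1-\kappa\le\exp\{-c_0\min(|\omega|^2,1)\}.
\]

The Fourier transform of the measure in the lemma is
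\[
\hat p=\sum_{j=2}^L\binom Lj(\kappa\chi_1)^j\{(1-\kappa)\chi_0\}^{L-j}.
\]
Thus $|\hat p|\le R^L$. Since $\binom Lj\le L^2\binom{L-2}{j-2}$, also $|\hat p|\le L^2|\chi_1|^2R^{L-2}$. It follows that
\[
|\hat p(\omega)|\le e^{-c_0L|\omega|^2}\ \text{ for }|\omega|\le1,\qquad\int_{|\omega|>1}|\hat p|\le CL^2e^{-c_0L}.
\]
Fourier inversion gives the first claim. For the last claim, $\hat p$ differs from the characteristic function of $\tilde S_m(\theta)$ by at most $\P(\mathcal E_m^c)\to0$. After centering and scaling, it converges pointwise to $e^{-\omega'\Omega\omega/2}$ by the central limit theorem. The two displayed bounds give convergence in $L^1$, and hence uniform convergence of the densities.
\end{proof}

From here on, the assumptions of Theorem \ref{thm:match} are in force. We shrink $\Theta$ so that the first coordinate $\theta_1$ stays away from zero. For nonrandom $\theta$, write $T_i:=\Lambda(X_i'\theta)$. These scores are almost surely distinct. Let $\mathcal F$ be generated by $(T_i,D_i,\xi_i)_{i\le n}$. The weights are $\mathcal F$-measurable, and the observations are independent given $\mathcal F$. Define the cumulative imbalance
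\[
\Phi_N(t):=\sum_{i\le N}(D_i-K_i^N)\mathbf 1\{T_i\le t\}.
\]
For a function $g$ with total variation $\mathrm{TV}(g)$, summation by parts gives
\begin{equation}\label{eq:parts}
\Big|\sum_{i\le N}(D_i-K_i^N)g(T_i)\Big|\le\{\mathrm{TV}(g)+\sup|g|\}\sup_t|\Phi_N(t)|.
\end{equation}

Call a sample \emph{feasible} if it has enough controls for Step 2. This does not depend on $\theta$. Assumption \ref{a:enough} implies $\bar\pi<\gamma^*$, so under each rule a sample of size $N$ is infeasible with probability at most $Ce^{-c_0N}$. The weights always sum to at most $N$. Infeasible samples are therefore negligible in all moment bounds below.

\begin{lem}\label{lem:weights}
Let $n/2\le N\le N'\le n$ and $q<\infty$.
\begin{itemize}
\item[(i)] $\E[(K_i^N)^q\mid T_i,D_i]\le C$, uniformly in $\theta\in\Theta$.
\item[(ii)] Almost surely, if both samples are feasible, then for all $\theta$ simultaneously,
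\[
\sum_i|K_i^{N'}-K_i^N|\le2\sum_{N<j\le N'}(1+K_j^{N'}).
\]
\item[(iii)] $\big\|\sup_t|\Phi_N(t)|\big\|_q\le Cn^{1/3}\log n$, uniformly in $\theta\in\Theta$.
\end{itemize}
\end{lem}

\begin{proof}
Given the scores, the $D_i$ are independent Bernoulli variables with means $\gamma_\theta(T_i)\le1-\eta$.

\medskip
\emph{With replacement.} Fewer than $M$ controls lie between a treated unit and any of its matches. Hence $MK_i^N$ is at most the number of treated units lying between the $M$th control to the left of $i$ and the $M$th control to its right. This number is stochastically dominated by a sum of $2M$ geometric variables, which proves (i). For the same reason, $|\Phi_N(t)|$ is at most $2M$ times the longest run of treated units in the ordered sample. That run has length at least $r$ with probability at most $n(1-\eta)^r$, which proves (iii).

For (ii), each new treated unit adds total weight one. An old treated unit changes its matches only by replacing old controls with new ones. Each replacement moves weight $1/M$ to a new control, so the replacements contribute at most $2\sum_{j>N}K_j^{N'}$.

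\medskip
\emph{Without replacement.} Part (i) is immediate. For (ii), replace each treated unit by $M$ copies that need one control each. Add the new controls one at a time and then the new copies, so that every intermediate sample is feasible. It suffices to show that each addition changes the set of used controls by at most two elements.

Under the greedy rule, compare the runs before and after the addition. From the time the new unit takes effect, one run has exactly one more available control than the other. This persists: the next copy either makes the same choice in both runs, or takes the extra control in one run, in which case its choice in the other run becomes the extra control. Only the final extra control and the new unit can change status.

Under the optimal rule, the set of used controls is unique, because the subset sums of the $\xi_i$ are almost surely distinct. The symmetric difference of optimal assignments before and after the addition consists of alternating paths and cycles. Consider a component that does not contain the new unit. Exchanging it between the two assignments preserves feasibility and the sum of their costs, including the tie-breaking costs. Both therefore remain optimal. If the component were a path, it would end at controls and change the used set, so it is a cycle. Only the two ends of the path that contains the new unit can change status. This proves (ii).

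For (iii), note that under either rule no unused control lies between a treated unit and one of its matches. Let $u\le t<u'$ be the scores of the nearest unused controls on the two sides of $t$, taken to be infinite if there are none. Then $\Phi_N(u)=\Phi_N(u')=0$, and every control strictly between $u$ and $u'$ is used. Hence
\[
M\Phi_N(t)=\sum_{u<T_i\le t}\{(M+1)D_i-1\}=-\sum_{t<T_i<u'}\{(M+1)D_i-1\}.
\]
It follows that $\sup_t|\Phi_N(t)|\le2\max_{\mathcal I}\sum_{i\in\mathcal I}(D_i-\gamma^*)$, where $\mathcal I$ ranges over the sets of units with consecutive ranks, including the empty set.

Put $x:=n^{-1/3}$. By Assumption \ref{a:enough} and Chernoff's bound, at most $Cnx$ units have $\gamma_\theta(T_i)>\gamma^*-x$, except with probability $O(n^{-q})$. Apply Hoeffding's inequality given the scores, with a union bound over the at most $n^2$ nonempty sets $\mathcal I$. Except with probability $O(n^{-q})$, every $\mathcal I$ satisfies
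\[
\sum_{i\in\mathcal I}(D_i-\gamma^*)\le-x(|\mathcal I|-Cnx)+C\sqrt{|\mathcal I|\log n}\le Cnx^2+\frac{C\log n}x.
\]
Since $|\Phi_N|\le n$ always, (iii) follows.
\end{proof}

\begin{lem}\label{lem:cont}
As $\theta\to\theta_0$:
\begin{itemize}
\item[(i)] the law of $(T_\theta,D)$ converges in total variation;
\item[(ii)] $\E[g(X)\mid T_\theta]\to\E[g(X)\mid T]$ in $L^2$ for every bounded measurable $g$;
\item[(iii)] $\E[D(Y-\nu_\theta-\tau)]=b'(\theta-\theta_0)+o(|\theta-\theta_0|)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X_{-1}$ collect all covariates but the first, and let $f(x_1,x_{-1})$ be the conditional density of the first covariate. The signed measure $\E[g(X)\mathbf 1\{X'\theta\in\cdot\}]$ has density
\[
f_\theta^g(t)=|\theta_1|^{-1}\,\E\Big[(gf)\Big(\frac{t-X_{-1}'\theta_{-1}}{\theta_1},\,X_{-1}\Big)\Big].
\]
Translations and dilations are continuous in $L^1$, so $f_\theta^g\to f_{\theta_0}^g$ in $L^1$ by dominated convergence. Taking $g=\pi$ and $g=1-\pi$ gives (i).

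For (ii), let $\Pi_\theta$ denote conditional expectation given $T_\theta$, and let $\Pi:=\Pi_{\theta_0}$. The map $(x,y)\mapsto x^2/y$ is Lipschitz on $\{|x|\le Cy\}$. Hence
\[
\|\Pi_\theta g\|_2^2=\int(f_\theta^g)^2/f_\theta^1\to\|\Pi g\|_2^2.
\]
Also $\Pi_\theta\Pi g\to\Pi g$, since $\Pi g$ is an $L^2$ limit of Lipschitz functions of $T$ and $T_\theta\to T$ uniformly. Therefore
\[
\|\Pi_\theta g-\Pi g\|_2^2=\|\Pi_\theta g\|_2^2+\|\Pi g\|_2^2-2\E[g\,\Pi_\theta\Pi g]\to0.
\]

For (iii), unconfoundedness gives $\nu_\theta=\E[(1-\pi)\mu_0\mid T_\theta]/(1-\gamma_\theta)$, and so
\[
\E[D(Y-\nu_\theta-\tau)]=\E[\pi(\mu_0-\nu_\theta)]=\E\Big[\frac{\Cov(\pi,\mu_0\mid T_\theta)}{1-\gamma_\theta}\Big].
\]
One of $\pi$ and $\mu_0$ is $\zeta$. The other equals
\[
F(X'\theta)-F'(X'\theta)X'(\theta-\theta_0)+O(|\theta-\theta_0|^2).
\]
Substitute this expansion, note that $X'\theta$ is a function of $T_\theta$, and apply (ii).
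\end{proof}

\begin{lem}\label{lem:lln}
Let $\theta_n\to\theta_0$ and $K_i:=K_i^n(\theta_n)$. Let $g_n$ be uniformly bounded functions with $g_n(T_{\theta_n})\to g(T)$ in $L^2$. Then
\begin{align*}
\frac1n\sum_iK_ig_n(T_i)&\pto\E[(1-\gamma)\rho\,g(T)],\\
\frac1n\sum_iK_i^2g_n(T_i)&\pto\E[(1-\gamma)\{\rho^2+v(\rho)\}g(T)].
\end{align*}
\end{lem}

\begin{proof}
By Lemma \ref{lem:weights}(i), the Cauchy--Schwarz inequality and approximation in $L^2$, we may take $g_n=g$ Lipschitz on the bounded range of the scores. The first limit then follows from \eqref{eq:parts}, Lemma \ref{lem:weights}(iii) and the law of large numbers for $\sum_iD_ig(T_i)$. Without replacement $K_i^2=K_i/M$, which gives the second limit.

With replacement, we first bound the variance. Resample one observation, and let $K^*$ be the largest weight in the original sample, the new sample and the sample without that observation. By Lemma \ref{lem:weights}(ii), $\sum_iK_i^2g(T_i)$ changes by at most $C(1+K^*)^2$. Lemma \ref{lem:weights}(i) with $q=8$ gives $\E(1+K^*)^4\le C\sqrt n$. By the Efron--Stein inequality, the variance of the sum is $O(n^{3/2})$.

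It remains to find the mean. Let $f_{n,d}$ and $f_d$ be the densities of $\P\{T_\theta\in\cdot\,,D=d\}$ at $\theta_n$ and $\theta_0$. By Lemma \ref{lem:cont}(i), the function $t\mapsto n\int_t^{t+x/n}f_{n,d}$ converges in $L^1$ to $xf_d$ for each $x$. Every subsequence thus has a further subsequence along which this convergence holds for almost every $t$ and all rational $x$. Fix such a $t$ with $f_0(t)>0$, and condition on $T_1=t$ and $D_1=0$. The points $n(T_j-t)$ of the other controls and of the treated units converge to independent Poisson processes with rates $f_0(t)$ and $f_1(t)=\rho(t)f_0(t)$.

Let $\Gamma_-$ and $\Gamma_+$ be the distances from the origin to the $M$th control on each side. Unit 1 is used by exactly the treated points in $(-\Gamma_-/2,\Gamma_+/2)$. Hence $MK_1$ converges in law to a mixed Poisson variable with mean parameter $\rho(t)\Gamma/2$, where $\Gamma$ is Gamma$(2M,1)$. This variable has mean $M\rho$ and variance $M\rho+M\rho^2/2$. Lemma \ref{lem:weights}(i) gives uniform integrability, so
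\[
\E[K_1^2\mid T_1=t,D_1=0]\to\rho(t)^2+v(\rho(t)),
\]
and these conditional moments are uniformly bounded. Integrating against $gf_{n,0}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:match}}\label{sub:proof}

\begin{proof}
We check Assumptions \ref{a:stable} and \ref{a:limit} for the statistic \eqref{eq:U}. With $\varepsilon_i:=Y_i-\nu_\theta(T_i)$,
\begin{equation}\label{eq:decomp}
U_N(\theta)=\sum_{i\le N}D_i(\varepsilon_i-\tau)-\sum_{i\le N}K_i^N\varepsilon_i+\Delta_N,
\end{equation}
where $\Delta_N:=\sum_{i\le N}(D_i-K_i^N)\nu_\theta(T_i)$. By \eqref{eq:parts}, Assumption \ref{a:score}(iii) and Lemma \ref{lem:weights}(iii), $\|\Delta_N\|_q\le Cn^{1/3}\log n$. Given $\mathcal F$, the residuals $\varepsilon_i$ of the controls are independent and centered, with bounded moments of every order.

\medskip
\emph{Assumption \ref{a:stable}(i).} Let $q\ge2$, $N:=n-m$, $N':=n-m'$ and $w_i:=K_i^{N'}-K_i^N$. The first sum in \eqref{eq:decomp} changes by at most $m$ independent terms, whose means are $O(n^{-1/2})$ by Lemma \ref{lem:cont}(iii). The $L^q$ norm of this change is at most $C\sqrt m$.

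For the second sum, Lemma \ref{lem:weights}(i)--(ii) shows that $\sum_i|w_i|$ is $O(m)$ and $\sum_iw_i^4$ is $O(n)$ in every $L^q$. H\"older's inequality gives $\sum_iw_i^2\le(\sum_i|w_i|)^{2/3}(\sum_iw_i^4)^{1/3}$. By the Marcinkiewicz--Zygmund inequality given $\mathcal F$,
\[
\Big\|\sum_iw_i\varepsilon_i\Big\|_q\le C\Big\|\sum_iw_i^2\Big\|_{q/2}^{1/2}\le C\sqrt n\,(m/n)^{1/3}.
\]
Finally, $n^{1/3}\log n\le C\sqrt n\,(m/n)^{1/7}$ for $m\ge1$. The assumption holds with $a=1/7$.

\medskip
\emph{Assumption \ref{a:stable}(ii).} The weights $K_j^n(\hat\theta)$ are exchangeable and sum to at most $n$, so each has mean at most one. Lemma \ref{lem:weights}(ii) then gives $\sum_i|K_i^n(\hat\theta)-K_i^{n-m}(\hat\theta)|=O_p(m)$. Since $\max_{i\le n}|Y_i|=o_p(n^{1/8})$, the difference $U_n(\hat\theta)-U_{n-m}(\hat\theta)$ is $o_p(n^{3/8})$ for $m\le n^{1/4}$.

\medskip
\emph{Assumption \ref{a:limit}.} Let $\theta=\theta_0+h_n/\sqrt n$ and $N=n$. Put $\tilde K_i:=K_i-(1-D_i)\rho_\theta(T_i)$, which is zero for treated units. Let $\psi_\theta$ be $\psi$ with $(\nu_\theta,\rho_\theta)$ in place of $(\nu,\rho)$. Then \eqref{eq:decomp} becomes
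\[
U_n(\theta)=\sum_i\psi_\theta(Z_i)-R_n+o_p(\sqrt n),\qquad R_n:=\sum_i\tilde K_i\varepsilon_i.
\]
By Lemma \ref{lem:cont}, $\psi_\theta\to\psi$ in $L^2$, $\E\psi=0$ and $\sqrt n\,\E\psi_\theta\to b'h$. Hence
\[
n^{-1/2}U_n(\theta)=n^{-1/2}\sum_i\psi(Z_i)+b'h-n^{-1/2}R_n+o_p(1).
\]

Let $u$ be any linear combination of $\psi$ and the coordinates of $s$, and put $L_n:=\sum_iu(Z_i)$. The functions $\rho_\theta$, $\sigma_\theta^2$ and $\Cov(Y,u\mid T_\theta,D=0)$ are bounded and converge in $L^2$ by Lemma \ref{lem:cont}(ii). Lemma \ref{lem:lln} and the law of large numbers therefore give
\begin{align*}
\frac1n\Var(R_n\mid\mathcal F)&=\frac1n\sum_i\tilde K_i^2\sigma_\theta^2(T_i)\pto V,\\
\frac1n\Cov(R_n,L_n\mid\mathcal F)&=\frac1n\sum_i\tilde K_i\Cov\big(Y_i,u(Z_i)\mid T_i,D_i=0\big)\pto0.
\end{align*}
Given $\mathcal F$, the summands of $tR_n+L_n$ are independent, and $\E[R_n\mid\mathcal F]=0$. Lyapunov's condition holds because $n^{-3/2}\sum_i(1+K_i)^3\pto0$. Apply the resulting normal approximation of characteristic functions to $tR_n+L_n$ and to $L_n$. For each real $t$, it yields
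\[
\E\big[e^{\mathrm i(tR_n+L_n)/\sqrt n}\mid\mathcal F\big]=e^{-t^2V/2}\,\E\big[e^{\mathrm iL_n/\sqrt n}\mid\mathcal F\big]+o_p(1).
\]
Taking expectations shows that $R_n/\sqrt n$ is asymptotically $\mathcal N(0,V)$ and asymptotically independent of the normalized sums of $\psi$ and $s$. Assumption \ref{a:limit} thus holds with $(A,B)$ centered normal and
\[
\Var(A)=\E\psi^2+V,\qquad\Cov(B,A)=\E[s\psi],\qquad\Var(B)=\Omega.
\]

Theorem \ref{thm:plug} gives $U_n(\hat\theta)/\sqrt n\dto\mathcal N(0,\bar\pi^2\Sigma)$. Since $n^{-1}\sum_iD_i\pto\bar\pi$, the result follows.
\end{proof}

\subsection{Proof of Corollary \ref{cor:ate}}

\begin{proof}
Let $\tau_c:=\E[Y(1)-Y(0)\mid D=0]$. Let $U_N^c$ be the statistic \eqref{eq:U} with the two groups exchanged, so that it is centered at $-\tau_c$. Then $n(\hat\tau_e-\tau_e)$ is the value at $N=n$ and $\theta=\hat\theta$ of
\[
U_N(\theta)-U_N^c(\theta)+\sum_{i\le N}\{D_i\tau+(1-D_i)\tau_c-\tau_e\}.
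\]
Each of the three terms satisfies Assumption \ref{a:stable}, and so does their sum. In the verification of Assumption \ref{a:limit}, the influence functions add up to $\psi_e$. Lemma \ref{lem:cont}(iii), applied to both groups, gives the drift vector $-c_e$. The two terms of the form $R_n$ involve disjoint sets of units, so they are independent given $\mathcal F$, and their limiting variances add up to $V_e$. Theorem \ref{thm:plug} gives a centered normal limit with variance $\E[(\psi_e-c_e'J^{-1}s)^2]+V_e$. Finally, $\E[s\psi_e]=c_e$ and $J=\Omega$, which yields the stated formula.
\end{proof}

\end{document}
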